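\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\G{\Gamma}
\def\M{{\cal M}}
\def\W{{\cal W}}
\def\C{{\cal C}}
\def\LL{{\cal L}}
\def\OO{{\cal O}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{The Betti foliation and Arbarello's conjecture\\ for arbitrary gap sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We extend Arbarello's conjecture from the first non-gap of a Weierstrass point to its whole gap sequence: for any prescribed type of weight $w$, every compact subvariety of $\M_g$ of dimension at least $w-1$ contains a curve with a Weierstrass point of that type or of a more special one. The proof uses the Betti foliation of the universal Jacobian.
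\end{abstract}

\section{Introduction}

Let $\M_g$ be the moduli space of smooth complex curves of genus $g\ge2$. For $2\le n\le g$ the curves $\G$ having a point $p$ with $h^0(\G,np)\ge2$ form a subvariety $\W_n\subset\M_g$ of codimension $g-n$, studied by Arbarello in \cite{arb}. The assertion that $\W_n$ meets every compact subvariety of dimension $g-n$ is known as Arbarello's conjecture, and it is the main theorem of Krichever's paper \cite{kr}. The case $n=2$ contains the bound of Diaz \cite{diaz}: compact subvarieties of $\M_g$ have dimension at most $g-2$. Other proofs of this bound were given in \cite{lo,gk}; see \cite{cy} for a recent survey, and \cite{am} for the geometry of the flag of the $\W_n$.

The locus $\W_n$ records only the first non-gap of a Weierstrass point. A general condition on the gap sequence is given by a {\it type}, that is, by integers
\begin{equation}\label{type}
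0<n_1<n_2<\cdots<n_r<g+r,\qquad r\ge1,
\end{equation}
and requires the $i$-th positive non-gap to be at most $n_i$. The {\it weight} of the type is
\begin{equation}\label{weight}
w=\sum_{i=1}^r\,(g+i-n_i).
\end{equation}
The corresponding locus has expected codimension $w$ in $\M_{g,1}$ and $w-1$ in $\M_g$. For primitive semigroups of weight less than $g$ it has a component of exactly this codimension \cite{eh,ko}. Its virtual class is a polynomial in $\psi$ and the $\lambda$-classes \cite{ls}, but with coefficients of both signs, so that positivity on compact subvarieties is not apparent. We prove the analog of Arbarello's conjecture for all these loci.

\begin{theo}\label{main}
Let $(n_1,\ldots,n_r)$ be a type of weight $w$. Every compact subvariety $X\subset\M_g$ of dimension at least $w-1$ contains a curve $\G$ with a point $p$ such that
\[
h^0(\G,n_ip)\ge i+1,\qquad i=1,\ldots,r.
\]
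\end{theo}

For $w<g$ the types of weight $w$ correspond to the partitions of $w$. The partition with one part, $r=1$, gives $w-1=g-n_1$ and the theorem of \cite{kr}. The opposite partition, $n_i=g+i-1$, gives the following statement: {\it every compact subvariety of dimension $d$ contains a curve with a nonzero holomorphic differential vanishing to order at least $g+d$ at one point}. Rectangular partitions give a curve with $\dim|np|\ge r$ on every compact subvariety of dimension $r(g+r-n)-1$, for $r\le n<g+r$.

Theorem \ref{main} is deduced from a stronger statement, Theorem \ref{pointed}, in which the points are marked in advance and the poles may be distributed among several of them. We also obtain two dimension bounds. A compact subvariety of $\M_{g,1}$ along which the first $j$ gaps are constant has dimension at most $g-j$ (Theorem \ref{gaps}). A compact subvariety of $\M_g$ along which the Jacobians have a fixed factor of dimension $a$ has dimension at most $g-a$ (Theorem \ref{fixed}).

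The proofs do not depend on \cite{kr}. They use the Betti foliation of the universal Jacobian, whose pull-back by $(\G,p,q)\mapsto q-p$ is the foliation by periods of real normalized differentials of the third kind considered in \cite{gk}. Two known results about it are essential. The first is the formula $\theta^g=g!\,[0]$ for the class of the zero section \cite{dm,hain}; the resulting relation $\theta^{g+1}=0$ was used in \cite{cgjz} to recover the vanishing theorem of \cite{lo}. The second is Gao's criterion \cite{gao} for the rank of the Betti map, which followed the work \cite{acz} and rests on the mixed Ax--Schanuel theorem. Ax--Schanuel was applied earlier to compact subvarieties of ${\cal A}_g$ in \cite{gmst}.

These tools are recalled in Section 2. In Section 3 we bound families of Jacobians with a fixed factor, and deduce that over a compact base suitable Brill--Noether loci have maximal Betti rank. Such a locus has to meet the zero section. This alone is not enough, because one of the meromorphic functions so obtained may be the constant. In Section 4 we exclude the constant by an inequality for Chern classes and prove the main theorem.

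\section{The Betti foliation over a compact base}

We fix a level 3 structure throughout and omit it from the notation, so that the moduli spaces $\M_{g,k}$ are smooth quasi-projective varieties with universal curves. This replaces each moduli space by a finite cover and does not affect the statements.

\begin{dfn}
A {\it compact family} is an irreducible projective variety $B$ with a finite morphism to $\M_{g,k}$, $k\ge1$. We denote by $\pi:\C\to B$ the family of curves, by $p_1,\ldots,p_k$ its disjoint sections, by $\psi_1,\ldots,\psi_k$ their cotangent classes, and by $J\to B$ the family of Jacobians.
\end{dfn}

Let $\LL$ be the universal line bundle of degree zero on $\C\times_BJ$, trivialized along $p_1$. The class
\[
\theta=-\tfrac12\,\pi_*\big(c_1(\LL)^2\big)
\]
is the principal polarization on each fiber of $J$ and is trivial on the zero section. Locally over the base, a point of a Jacobian with period matrix $\tau$ can be written as $x+\tau y$ with $x,y\in{\mathbb R}^g$. These are its {\it Betti coordinates}, and their level sets are the leaves of the Betti foliation. The form $\sum dx_i\wedge dy_i$ is a globally defined semipositive $(1,1)$-form on the universal Jacobian. It represents $\theta$, and its kernel is the tangent space to the leaf (see \cite[\S2]{dgh} and \cite{hain}). In particular $\theta$ is nef on $J$.

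\begin{dfn}
The {\it rank} of an irreducible subvariety $W\subset J$ is half the generic real rank of the Betti coordinates on $W$. Equivalently, it is the largest $l\le\dim W$ such that $\int_W\theta^lh^{\dim W-l}>0$, where $h$ is any ample class on $J$.
\end{dfn}

On the universal Jacobian one has
\begin{equation}\label{zero}
\theta^g=g!\,[0]
\end{equation}
in the rational Chow ring, where $[0]$ is the class of the zero section \cite{dm}; see also \cite{hain,cgjz}. Hence, for any morphism $f:G\to J$ from a projective variety, the class $\theta^g\cap[G]$ is represented by a cycle supported on $f^{-1}(0)$. Here and below we omit pull-backs from the notation. Therefore:
\begin{equation}\label{loc}
\begin{gathered}
\text{\it if a polynomial $c$ in Chern classes of bundles on $G$}\\
\text{\it vanishes on $f^{-1}(0)_{\rm red}$, then $c\,\theta^g\cap[G]=0$.}
\end{gathered}
\end{equation}
For example, $\theta^{g+1}=0$. If $\xi$ is ample on $B$, then $h=\theta+t\xi$ is ample on $J$ for large $t$, and $h\theta^g=t\xi\theta^g$. It follows that
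\begin{equation}\label{pos}
\int_W\xi^{\dim W-g}\,\theta^g>0\qquad\text{if $W\subset J$ has rank $g$.}
\end{equation}

The next lemma collects known facts, going back to Arakelov \cite{ar} and Diaz \cite{diaz}, in the form that we need.

\begin{lem}\label{basic}
Let $B$ be a compact family.

(i) The classes $\psi_\alpha$ are ample on $B$, and the image of $B$ in $\M_g$ has dimension at least $\dim B-1$.

(ii) The image of the Abel embedding $\C\to J$, $q\mapsto q-p_1$, has rank $\dim B+1$. In particular $\dim B\le g-1$, and compact subvarieties of $\M_g$ have dimension at most $g-2$.
\end{lem}

\begin{proof}
(i) The fibers of each forgetful map $\M_{g,k}\to\M_{g,1}$ are quasi-affine, so this map is finite on $B$. This gives the second assertion and reduces the first to $k=1$. The class $\kappa_1=12\lambda_1$ comes from an ample class on $\M_g$, and $\psi$ is relatively ample over $\M_g$. Hence $\psi+t\kappa_1$ is ample on $B$ for large $t$. The pull-back of $2\theta$ by the section $K_\G-(2g-2)p_1$ is $4g(g-1)\psi-\kappa_1$, so this class is nef. Adding $t$ times it to $\psi+t\kappa_1$, we see that $\psi$ is ample.

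(ii) The pull-back of $\theta$ to $\C$ is $\beta+[p_1]$, where $\beta=\frac12(c_1(\omega_\pi)+\psi_1)$. The two points $q,p_1$ define a finite map $\C\to\M_{g,1}\times\M_{g,1}$, so $\beta$ is ample by (i). Since $\theta$ is nef and $[p_1]$ is effective, $\int_\C\theta^{\dim\C}\ge\int_\C\beta^{\dim\C}>0$. The rank never exceeds $g$, so $\dim B\le g-1$. For the last assertion take for $B$ the preimage in $\M_{g,1}$ of an irreducible compact subvariety of $\M_g$.
\end{proof}

Let $\eta$ be the geometric generic point of $B$. An abelian variety $A$ over $\eta$ spreads out to a polarized family over a variety generically finite over $B$. We denote by $\var A$ the dimension of the image of its moduli map. This number depends only on the set of simple isogeny factors of $A$. We say that a subvariety {\it generates} an abelian variety if it lies in no translate of a proper abelian subvariety.

\begin{theo}[Gao]\label{gao}
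Let $W\subset J$ be an irreducible subvariety dominating $B$, and let $W'$ be an irreducible component of $W_\eta$. Suppose that $W'$ generates $J_\eta$, and that
\begin{equation}\label{crit}
\dim\sigma(W')+\var A\ge\dim A
\end{equation}
for every surjective homomorphism $\sigma:J_\eta\to A$. Then $W$ has rank $g$.
\end{theo}

This is a consequence of the case $l=g$ of \cite[Theorem 1.1(i)]{gao}, applied over a finite cover of $B$ on which $W'$ is defined. That theorem says that a generating subvariety has rank less than $g$ if and only if, for some quotient $A$, its image in the universal family of abelian varieties of dimension $\dim A$ has dimension less than $\dim A$. The dimension of this image is at least the left-hand side of (\ref{crit}).

\section{Fixed factors and loci of maximal rank}

To verify (\ref{crit}) we need to know that large quotients of the Jacobian vary sufficiently. We begin with a statement that does not involve compactness.

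\begin{lem}\label{curves}
Let $A$ be a complex abelian variety of dimension $a\ge3$. Let $u_s:\G_s\to A$, $s\in S$, be an algebraic family of maps from smooth curves of genus $\gamma$, each birational onto a curve generating $A$. Then the image of $S$ in $\M_\gamma$ has dimension at most $\gamma-a$.
\end{lem}

\begin{proof}
Passing to a subvariety, we may assume that $S$ is smooth, irreducible and quasi-finite over $\M_\gamma$. Composing with translations gives a family $u_t$ parametrized by $T=S\times A$, and we must show that $\dim T\le\gamma$.

Fix a general $t$ and write $u:\G\to A$ for $u_t$. Let $\phi:\G\to\Sigma$ be the map onto the normalization of the image of the Gauss map $\G\to\PP(T_0A)=\PP^{a-1}$. This image spans $\PP^{a-1}$, because $u(\G)$ generates $A$. On $\Sigma$ we have the tautological sequence of vector bundles
\[
0\to M_0^{-1}\to T_0A\otimes\OO_\Sigma\to N_0\to0 .
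\]
Put $M=\phi^*M_0$ and $N=\phi^*N_0$. Then $M^{-1}$ is the saturation of $T_\G$ in $u^*T_A$. Hence $M\subset K_\G$ and $h^0(M)\le\gamma$, while $N$ is the normal sheaf of $u$ modulo torsion.

A generating curve has finite stabilizer in $A$. So the map $t\mapsto u_t(\G_t)$ from a dense open subset of $T$ to the Hilbert scheme of $A$ has finite fibers, and it is an immersion at a general point. An embedded first order deformation of a reduced curve is determined by its restriction to the smooth locus. Therefore the characteristic map is injective:
\begin{equation}\label{char}
T_tT\hookrightarrow H^0(\G,N).
\end{equation}

To estimate $h^0(N)$ we use a standard exact sequence (cf.\ \cite{laz}). Let $y_1,\ldots,y_{a-2}$ be general points of $\Sigma$. By the general position theorem \cite[III.1]{acgh}, their span cuts on $\Sigma$ exactly the reduced divisor $\sum y_i$. Projection from this span gives
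\[
0\to\bigoplus_{i=1}^{a-2}\OO(y_i)\to N_0\to M_0\Big(-\sum y_i\Big)\to0 .
\]
Indeed, a vector of $T_0A$ representing $y_i$ defines a section of $N_0$ vanishing at $y_i$. These sections embed $\bigoplus\OO(y_i)$ in the kernel of the projection, which has the same rank and degree. With $\Phi_i=\phi^*y_i$ we get
\[
h^0(N)\le\nu:=\sum_i h^0(\Phi_i)+h^0\Big(M-\sum_i\Phi_i\Big),
\]
and every term on the right is positive.

Consider the collections consisting of general points $y_1,\ldots,y_{a-2}$ and divisors $E_i\in|\Phi_i|$, $E'\in|M-\sum\Phi_i|$. They form a variety of dimension $\nu-1$, which maps to $|M|$ by taking $E'+\sum E_i$. The sum determines the divisors $E_i,E'$ up to finitely many choices.

If $\Sigma$ has positive genus, then the class of $E_i$ determines $y_i$ up to finitely many choices, since $\phi^*$ has finite kernel on ${\rm Pic}\,\Sigma$. Thus $\nu\le h^0(M)\le\gamma$, and (\ref{char}) finishes the proof.

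If $\Sigma$ is rational, the fibers of the map to $|M|$ have dimension at most $a-2$, so
\[
h^0(N)\le\gamma+a-2 .
\]
The trace $\tr:H^0(\G,N)\to H^0(\Sigma,N_0)$ is surjective, and $h^0(N_0)\ge\deg M_0+a-1\ge2a-2$. So the sections of $N$ whose trace comes from a constant vector of $T_0A$ form a subspace of codimension at least $a-2$, hence of dimension at most $\gamma$. It remains to show that this subspace contains $T_tT$.

Near a general $t$ the maps $\phi_t:\G_t\to\Sigma_t$ form a family, and all $\Sigma_t$ are rational. Therefore
\[
c(t)=\sum_{q\in\phi_t^{*}y}u_t(q)\in A
\]
does not depend on $y\in\Sigma_t$. Differentiate this identity along $v\in T_tT$, taking for $y$ a general point that varies holomorphically with $t$. Modulo the tangent line common to all the points $q$, the derivative of $u_t(q)$ is the value at $q$ of the section (\ref{char}) associated with $v$. Hence the trace of that section is the image of the constant vector $\partial_vc$, as required.
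\end{proof}

\begin{theo}\label{fixed}
Let $X\subset\M_g$ be an irreducible compact subvariety. Suppose that a fixed abelian variety $A$ of dimension $a$ is a quotient of the Jacobian of a general curve of $X$. Then $\dim X\le g-a$.
\end{theo}

\begin{proof}
By Lemma \ref{basic} we may assume $a\ge3$. Maps from curves of $X$ to $A$ are parametrized by countably many varieties. So there is a smooth irreducible $S$, quasi-finite and dominant over $X$, with a family of maps $\G_s\to A$ whose images generate $A$. After shrinking $S$, the normalizations $\G'_s$ of the images form a smooth family of some genus $\gamma$, $a\le\gamma\le g$, and we have a family of covers $\varphi_s:\G_s\to\G_s'$. By Lemma \ref{curves} there is a smooth irreducible locally closed $S'\subset S$, with
\[
\dim S'\ge\dim X-(\gamma-a),
\]
along which $\G'_s$ is a fixed curve $\G'$.

The closure $X'$ of the image of $S'$ in $X$ is compact. Apply Lemma \ref{basic}(ii) to its preimage in $\M_{g,1}$. We find that the Betti coordinates of $q-p$, as functions of $s\in S'$ and $p,q\in\G_s$, have generic real rank $2(\dim S'+2)$.

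On the other hand, locally on $S'$ there is a family of isogenies $J(\G_s)\to J(\G')\times P_s$, with $\dim P_s=g-\gamma$, whose first component is the norm map. It changes the Betti coordinates by a constant invertible matrix. The first component of $q-p$ is $\varphi_s(q)-\varphi_s(p)$, which lies on the fixed surface $\G'-\G'\subset J(\G')$. The second component has only $2(g-\gamma)$ Betti coordinates. Hence $\dim S'+2\le2+g-\gamma$, and $\dim X\le(g-\gamma)+(\gamma-a)$.
\end{proof}

The next lemma encodes the bounds for all the quotients of $J_\eta$ in a single subvariety.

\begin{lem}\label{Y}
Let $B$ be a compact family whose image in $\M_g$ has dimension $m$. There is an irreducible subvariety $Y\subset J_\eta$ of dimension $m$ such that $\dim\sigma(Y)\le\var A$ for every surjective homomorphism $\sigma:J_\eta\to A$.
\end{lem}

\begin{proof}
Choose simple abelian subvarieties $A_j\subset J_\eta$, of dimensions $g_j$, such that $\prod A_j\to J_\eta$ is an isogeny. Spread them out, with polarizations and level structures, over a smooth variety $S$ generically finite over $B$, and let $\mu_j$ be their moduli maps. At a general point $s$ let $\Omega_j\subset T_s^*S$ be the image of the codifferential of $\mu_j$. For a set of indices $I$ put
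\[
v(I)=\dim\sum_{j\in I}\Omega_j=\var\prod_{j\in I}A_j .
\]
The component through $s$ of the fiber of $(\mu_j)_{j\in I}$ has codimension $v(I)$ in $S$. The closure of its image in $\M_g$ is therefore a compact subvariety of dimension at least $m-v(I)$, along which the Jacobians have a fixed quotient of dimension $\sum_{j\in I}g_j$. Theorem \ref{fixed} gives
\begin{equation}\label{rado}
v(I)+\sum_{j\notin I}g_j\ge m\qquad\text{for all }I.
\end{equation}

We now use Rado's theorem (\cite{rado}; see \cite[\S11.2]{ox}). It says that, given subspaces $U_1,\ldots,U_g$ of a vector space, the largest number of linearly independent vectors that can be chosen, at most one from each $U_i$, is
\[
\min_{R\subset\{1,\ldots,g\}}\Big(\dim\sum_{i\in R}U_i+g-|R|\Big).
\]
Apply it to the list in which $\Omega_j$ is repeated $g_j$ times. By (\ref{rado}) we can choose $m$ independent vectors, of which $m_j\le g_j$ are taken from $\Omega_j$. Then $\sum m_j=m$, and $\sum_{j\in I}m_j\le v(I)$ for all $I$.

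Let $Y$ be the sum of irreducible subvarieties $Y_j\subset A_j$ of dimensions $m_j$. It has dimension $m$. Given $\sigma$, let $I=\{j:\sigma(A_j)\ne0\}$. The simple isogeny factors of $A$ are the $A_j$ with $j\in I$. Hence $\dim\sigma(Y)\le\sum_{j\in I}m_j\le v(I)=\var A$.
\end{proof}

We turn to Brill--Noether loci. Fix a type (\ref{type}) of weight $w$, and a chain
\begin{equation}\label{chain}
0<D_1<D_2<\cdots<D_r,\qquad \deg D_i=n_i,
\end{equation}
of effective divisors which are fixed integral combinations of the marked points. We label the points so that $p_1\le D_1$. Define
\[
W(D_\bullet)=\{L\in J:\ h^0(L(D_i))\ge i,\ \ i=1,\ldots,r\}.
\]
Choose a combination $E\ge D_r$ of the marked points with $\deg E\ge2g$, and consider the vector bundle $F=\pi_*\LL(E)$ on $J$.

\begin{lem}\label{rank}
If $B$ is a compact family with $\dim B\ge w$, then $W(D_\bullet)$ has an irreducible component of rank $g$ and of dimension at least $g+r$.
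\end{lem}

\begin{proof}
The bundle $F$ is a subbundle of corank $g$ in $P=\pi_*(\LL(E)/\LL(-p_1))$. The subbundle $P_i=\pi_*(\LL(D_i)/\LL(-p_1))$ of $P$ has rank $n_i+1$, and $H^0(L(D_i))$ is the kernel of $P_i\to P/F$ at the point $L$. So $W(D_\bullet)$ is a Kempf--Laksov degeneracy locus of expected codimension $\sum(g+i-n_i-1)=w-r$. By \cite[Theorem 14.3]{fu}, each of its components has dimension at least $g+\dim B-(w-r)\ge g+r$.

Let $Z\subset J_\eta$ be the locus defined in the same way by the divisors $D_i-p_1$. Its expected codimension is $w$, and $w<g$ by Lemma \ref{basic}. On a single Jacobian the bundles of the form $P$, $P_i$ have numerically trivial Chern classes, while $c(F)=e^{-\theta}$ \cite[VII.4]{acgh}. Put $w_i=g+i-n_i$ and $l_i=w_i+r-i$. By the Kempf--Laksov formula \cite[Theorem 14.3]{fu}, $Z$ supports a cycle numerically equivalent to
\[
\det\left(\frac1{(w_i-i+j)!}\right)\theta^w=\frac{\prod_{i<j}(l_i-l_j)}{\prod_il_i!}\;\theta^w .
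\]
The coefficient is positive. Hence $Z$ meets every subvariety of $J_\eta$ of dimension at least $w$.

Embed $\G=\C_\eta$ in $J_\eta$ by $q\mapsto q-p_1$, and take $Y$ from Lemma \ref{Y}. By Lemma \ref{basic} we have $w-1\le m<g$. Since $\G$ generates $J_\eta$, the sum $Y+\G$ has dimension $m+1\ge w$. Thus $Z$ meets every translate of $-(Y+\G)$, which means that $Z+\G+Y=J_\eta$. Consequently
\[
Z_0+\G+Y=J_\eta
\]
for some irreducible component $Z_0$ of $Z$.

By the definitions, $Z_0+\G\subset W(D_\bullet)_\eta$. Let $W'$ be an irreducible component of $W(D_\bullet)_\eta$ containing $Z_0+\G$, and let $W$ be the corresponding component of $W(D_\bullet)$. The variety $W'$ contains a translate of $\G$, so it generates $J_\eta$. For every surjection $\sigma:J_\eta\to A$ we have $\sigma(W')+\sigma(Y)=A$, and therefore
\[
\dim\sigma(W')\ge\dim A-\dim\sigma(Y)\ge\dim A-\var A .
\]
By Theorem \ref{gao}, $W$ has rank $g$.
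\end{proof}

\section{Proof of the main theorem}

We regard elements of the fiber $F_L=H^0(L(E))$ as meromorphic sections of $L$. If $L$ is nontrivial, every nonzero such section has a pole. The next lemma turns this observation into an inequality. Fix a compact family $B$ and an ample $\QQ$-class $\xi$ on $B$, so small that all the classes $\psi_\alpha-\xi$ are ample.

\begin{lem}\label{chern}
Let $G$ be an irreducible projective variety of dimension $g+r+e$, where $r,e\ge0$. Let $f:G\to J$ be a morphism, and let $V\subset f^*F$ be a subbundle of rank $r$. Then
\[
\int_Gc_r(V^*)\,\xi^e\,\theta^g\ \ge\ \int_G\xi^{r+e}\,\theta^g\ \ge\ 0 .
\]
\end{lem}

\begin{proof}
The second inequality holds because $\xi$ and $\theta$ are nef. We prove the first by induction on $r$, for all $G$ and $e$ at once. The case $r=0$ is trivial. If $f(G)$ lies in the zero section, both integrals vanish.

Otherwise the line bundle $L$ at a general point of $G$ is nontrivial, and some element of $V$ has a pole at some marked point $p_\alpha$. Let $n\ge1$ be the largest order of pole at $p_\alpha$ that occurs in $V$ at a general point of $G$. The coefficient of order $n$ of the principal part defines a nonzero homomorphism
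\[
V\longrightarrow N:=\LL(np_\alpha)|_{p_\alpha}
\]
on all of $G$. Its image is ${\cal I}\otimes N$ for a nonzero ideal sheaf ${\cal I}$. Blowing up ${\cal I}$ does not change the integrals. So we may assume that there is an exact sequence of vector bundles
\[
0\to V'\to V\to N(-\Delta)\to0,
\]
where $\Delta$ is an effective Cartier divisor, possibly zero.

We have $c_1(N)=c_1(\LL|_{p_\alpha})-n\psi_\alpha$. The bundle $\LL|_{p_\alpha}$ is trivial on the zero section, so $c_1(\LL|_{p_\alpha})\,\theta^g=0$ by (\ref{loc}). The class $n\psi_\alpha-\xi$ is ample on $B$, so its pull-back to $G$ is represented by an effective $\QQ$-divisor. Hence
\[
c_r(V^*)\,\theta^g=(n\psi_\alpha+\Delta)\,c_{r-1}(V'^*)\,\theta^g=(\xi+\Delta')\,c_{r-1}(V'^*)\,\theta^g
\]
with $\Delta'$ an effective $\QQ$-divisor. Multiply by $\xi^e$ and integrate. The contribution of $\Delta'$ is nonnegative, by the induction hypothesis applied to $V'$ on each of its components. The contribution of $\xi$ is at least $\int_G\xi^{r+e}\theta^g$, by the induction hypothesis applied to $V'$ on $G$, with $e+1$ in place of $e$.
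\end{proof}

\begin{theo}\label{pointed}
Let $D_1<\cdots<D_r$ be a chain (\ref{chain}) of divisors supported at $k\ge1$ marked points, whose degrees form a type of weight $w$. Every compact subvariety of $\M_{g,k}$ of dimension at least $w$ contains a pointed curve on which
\[
h^0(D_i)\ge i+1,\qquad i=1,\ldots,r.
\]
\end{theo}

\begin{proof}
Let $B$ be an irreducible component of the subvariety with $\dim B\ge w$. By Lemma \ref{rank} there is an irreducible $W\subset W(D_\bullet)$ of rank $g$ and of dimension $g+r+e$, with $e\ge0$. The pairs consisting of a point $L\in W$ and a flag
\[
V_1\subset\cdots\subset V_r,\qquad \dim V_i=i,\qquad V_i\subset H^0(L(D_i)),
\]
form a closed subset of a flag bundle of $F$, and this subset maps onto $W$. Choose in it an irreducible closed subvariety $G$ such that the projection $f:G\to W$ is surjective and generically finite. Let $V\subset f^*F$ be the subbundle with fibers $V_r$. By Lemma \ref{chern} and (\ref{pos}),
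\begin{equation}\label{final}
\int_Gc_r(V^*)\,\xi^e\,\theta^g\ \ge\ \deg f\int_W\xi^{r+e}\,\theta^g\ >\ 0 .
\end{equation}

Over the zero section the bundle $\LL$ is trivial, and the constant function $1$ is a nowhere vanishing section of $F$. Suppose that $1\in V_r$ at every point of $f^{-1}(0)$; this includes the case when $f^{-1}(0)$ is empty. Then $c_r(V^*)$ vanishes on $f^{-1}(0)_{\rm red}$, and (\ref{loc}) contradicts (\ref{final}).

So there is a point of $G$ at which $L=\OO_\G$ and $1\notin V_r$. On the corresponding curve $H^0(D_i)$ contains the space $V_i\oplus{\mathbb C}\cdot1$ of dimension $i+1$, for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The preimage of $X$ in $\M_{g,1}$ is compact and has dimension at least $w$. Apply Theorem \ref{pointed} to it, with $D_i=n_ip_1$.
\end{proof}

For $r=k=1$, Theorem \ref{pointed} says that a compact subvariety of $\M_{g,1}$ on which the first $n$ gaps are $1,\ldots,n$ has dimension at most $g-n$. The same bound holds whatever the values of these gaps are.

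\begin{theo}\label{gaps}
Let $1\le j\le g$, and let $B\subset\M_{g,1}$ be an irreducible compact subvariety on which the first $j$ gaps at the marked point $p$ are constant. Then $\dim B\le g-j$.
\end{theo}

\begin{proof}
Suppose that $e=\dim B-(g-j+1)\ge0$. Let $n$ be the $j$-th gap, and let $s_1>\cdots>s_b=0$ be the non-gaps smaller than $n$. Then $b=n+1-j$ and $s_l\le n-l$. For $d\le n$ the numbers $h^0(dp)$ are constant on $B$. So $U=\pi_*\OO(np)$ is a vector bundle of rank $b$, and the order of pole filters it by subbundles whose successive quotients have classes $-s_l\psi$.

Let $G_d$ be the $d$-th symmetric power of $\C$ over $B$, mapped to $J$ by $D\mapsto\OO(D-dp)$. It parametrizes the lines in the spaces $H^0(L(dp))$. Let $H$ be the first Chern class of the dual of the tautological line bundle. Adding $p$ embeds $G_{d-1}$ in $G_d$, compatibly with $H$ and with the maps to $J$. The image is the zero divisor of the coefficient of order $d$ of the principal part, so its class is $H-d\psi$. Thus
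\begin{equation}\label{step}
(H-s\psi)\cap[G_d]=[G_{d-1}]+(d-s)\,\psi\cap[G_d].
\end{equation}
Starting from $[G_n]$, apply (\ref{step}) with $s=s_1,\ldots,s_b$ in turn. At the $l$-th step only indices $d\ge n-l+1>s_l$ occur. Hence
\[
\prod_{l=1}^b(H-s_l\psi)\cap[G_n]=\sum_{i=0}^ba_i\,\psi^{b-i}\cap[G_{n-i}],\qquad\text{with all }a_i>0 .
\]

The reduced preimage of the zero section in $G_n$ is $\PP(U)$, and on it the product on the left is $c_b(U\otimes\OO(1))=0$. Since $\dim G_n=g+b+e$, from (\ref{loc}) we get
\[
\sum_{i=0}^ba_i\int_{G_{n-i}}\psi^{b-i+e}\,\theta^g=0 .
\]
All the terms are nonnegative, so all of them vanish. The term with $i=b-1$ is an integral over $G_j$. Since $j\le g$, the variety $G_j$ maps birationally onto the locus $W(D_\bullet)$ with $r=1$ and $D_1=jp$. The weight of this type is $g-j+1\le\dim B$. By Lemma \ref{rank} and (\ref{pos}) the term is positive, a contradiction.
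\end{proof}

\begin{rem}
We do not improve the bound $g-2$ for arbitrary compact subvarieties of $\M_g$. Two natural strengthenings of Theorem \ref{main} are also not proved here. For a non-primitive semigroup the weight exceeds the codimension of the corresponding locus, and one may ask whether it can be replaced by Pflueger's effective weight \cite{pf}. One may also ask whether the locus of $d$-gonal curves meets every compact subvariety of complementary dimension. Lemma \ref{chern} uses that the poles lie at disjoint sections with ample cotangent classes, and it does not apply when the poles are allowed to collide.
\end{rem}

\begin{thebibliography}{99}

\bibitem{acz} Y.~Andr\'e, P.~Corvaja, U.~Zannier, {\it The Betti map associated to a section of an abelian scheme}, Invent. Math. {\bf 222} (2020), 161--202.

\bibitem{ar} S.~Arakelov, {\it Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 35} (1971), 1269--1293.

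\bibitem{arb} E.~Arbarello, {\it Weierstrass points and moduli of curves}, Compositio Math. {\bf 29} (1974), 325--342.

\bibitem{acgh} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, {\it Geometry of algebraic curves}, Vol.~I, Springer, 1985.

\bibitem{am} E.~Arbarello, G.~Mondello, {\it Two remarks on the Weierstrass flag}, arXiv:1204.6669.

\bibitem{cy} D.~Chen, F.~Yu, {\it An algebro-geometric perspective on the topology of moduli spaces of differentials}, arXiv:2601.13127.

\bibitem{cgjz} E.~Clader, S.~Grushevsky, F.~Janda, D.~Zakharov, {\it Powers of the theta divisor and relations in the tautological ring}, arXiv:1605.05425.

\bibitem{dm} C.~Deninger, J.~Murre, {\it Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. {\bf 422} (1991), 201--219.

\bibitem{diaz} S.~Diaz, {\it A bound on the dimensions of complete subvarieties of $\M_g$}, Duke Math. J. {\bf 51} (1984), 405--408.

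\bibitem{dgh} V.~Dimitrov, Z.~Gao, P.~Habegger, {\it Uniformity in Mordell--Lang for curves}, Ann. of Math. {\bf 194} (2021), 237--298.

\bibitem{eh} D.~Eisenbud, J.~Harris, {\it Existence, decomposition, and limits of certain Weierstrass points}, Invent. Math. {\bf 87} (1987), 495--515.

\bibitem{fu} W.~Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{gao} Z.~Gao, {\it Generic rank of Betti map and unlikely intersections}, Compositio Math. {\bf 156} (2020), 2469--2509; arXiv:1810.12929, Theorem 1.1. The published corrigendum leaves this criterion unchanged.

\bibitem{gk} S.~Grushevsky, I.~Krichever, {\it The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces}, Surveys in Differential Geometry {\bf 14}, International Press.

\bibitem{gmst} S.~Grushevsky, G.~Mondello, R.~Salvati Manni, J.~Tsimerman, {\it Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

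\bibitem{hain} R.~Hain, {\it Normal functions and the geometry of moduli spaces of curves}, in: Handbook of Moduli, Vol.~I, International Press, 2013, 527--578.

\bibitem{ko} J.~Komeda, {\it On primitive Schubert indices of genus $g$ and weight $g-1$}, J. Math. Soc. Japan {\bf 43} (1991), 437--445.

\bibitem{kr} I.~Krichever, {\it Real normalized differentials and Arbarello's conjecture}, Funct. Anal. Appl. {\bf 46} (2012), 110--120; arXiv:1112.6427.

\bibitem{laz} R.~Lazarsfeld, {\it A sampling of vector bundle techniques in the study of linear series}, in: Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989, 500--559.

\bibitem{ls} J.-M.~Liou, A.~Schwarz, {\it Weierstrass cycles in moduli spaces and the Krichever map}, arXiv:1207.0530.

\bibitem{lo} E.~Looijenga, {\it On the tautological ring of $\M_g$}, Invent. Math. {\bf 121} (1995), 411--419.

\bibitem{ox} J.~Oxley, {\it Matroid theory}, 2nd ed., Oxford University Press, 2011.

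\bibitem{pf} N.~Pflueger, {\it On non-primitive Weierstrass points}, arXiv:1608.05666.

\bibitem{rado} R.~Rado, {\it A theorem on independence relations}, Quart. J. Math. Oxford {\bf 13} (1942), 83--89.

\end{thebibliography}
\end{document}
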